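# The Kazhdan–Lusztig equivalence for Lie superalgebras at irrational level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kazhdan–Lusztig equivalence between affine Lie superalgebras and quantum supergroups for $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $F(4)$ and $G(3)$ at every irrational level, and for $D(2,1;a)$ at every level outside $\mathbb Q+\mathbb Qa$. We deduce it from a braided equivalence between the classical and quantum categories $\mathcal O$ of any symmetrizable contragredient Lie superalgebra. For Kac–Moody algebras this proves an expectation of Etingof and Kazhdan.

## 1. Introduction

### The problems and the previous results

Kazhdan and Lusztig [KL] identified a fusion tensor category of modules over an affine Lie algebra with the finite-dimensional modules over a quantum group. The analogue for superalgebras is stated as an expectation in [BFGT, §1.6] for $\mathfrak{gl}(m|n)$, and in [BFT] for $\mathfrak{osp}(2k|2l)$. To my knowledge, the best results so far are these.

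- The equivalence holds for $\mathfrak{gl}(1|1)$, by Creutzig–Lentner–Rupert [CLR] and Creutzig–Niu [CN].
- It holds for $\mathfrak{osp}(1|2n)$ at irrational levels, where the category is semisimple, by Creutzig–McRae–Yang [CMY]. That paper, from September 2026, lists $\mathfrak{gl}(1|1)$ as the only earlier case.
- Geer [Ge] proved a super Drinfeld–Kohno theorem for a formal parameter.
- McRae [Mc] recently proved a general rigidity theorem for vertex operator (super)algebras. It does not identify the categories.

The second problem concerns category $\mathcal O$. Etingof and Kazhdan proved that the classical and quantum categories $\mathcal O$ of a symmetrizable Kac–Moody algebra are braided equivalent for a formal parameter. For numerical $q$ not a root of unity they constructed a braided tensor functor [EK, Theorem 4.10]. In the remark following that theorem they state that they expect it to be an equivalence.

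### Results

Let $\mathfrak g=\mathfrak n_-\oplus\mathfrak h\oplus\mathfrak n_+$ be a complex Lie superalgebra with a nondegenerate even supersymmetric invariant form $(\,,)$. We assume:

- $\mathfrak h$ is even, abelian and finite-dimensional;
- $\mathfrak n_+$ and $\mathfrak n_-$ are generated by nonzero elements $e_i$ and $f_i$, respectively, of parity $p_i$ and weights $\alpha_i$ and $-\alpha_i$;
- the $\alpha_i\in\mathfrak h^*$ are linearly independent.

This includes $\mathfrak{gl}(m|n)$ and all symmetrizable contragredient Lie superalgebras, of finite or infinite dimension.

Put $Q=\sum\mathbb Z\alpha_i$ and $Q_+=\sum\mathbb N\alpha_i$. Fix a group of weights $Q\subset\Lambda\subset\mathfrak h^*$. Let $\Sigma\subset\mathbb C$ be the $\mathbb Q$-span of the numbers $(\lambda,\alpha_i)$ with $\lambda\in\Lambda$. **Throughout, we fix $\kappa\in\mathbb C\setminus\Sigma$**, and put $\hbar=1/\kappa$ and $q^x=e^{\pi i\hbar x}$. Thus
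$$\hbar\Sigma\cap\mathbb Z=\{0\}.\tag{1}$$
If the form is rational on $\Lambda$, every $\kappa\notin\mathbb Q$ is allowed.

Let $\mathcal D$ be category $\mathcal O$ with the Knizhnik–Zamolodchikov (KZ) tensor structure, and let $\mathcal O_q$ be category $\mathcal O$ of $U_q(\mathfrak g)$. Both have weights in $\Lambda$; see §2.

**Theorem A.**

(a) There is an equivalence of braided tensor categories $\mathcal F:\mathcal D\to\mathcal O_q$. It is the identity on underlying graded superspaces and takes Verma modules to Verma modules.

(b) Every braided tensor functor $\mathcal D\to\mathcal O_q$ with these two properties is an equivalence.

If $\mathfrak g$ is a Lie algebra, both statements also hold for the subcategories of purely even modules.

The functor of [EK, Theorem 4.10] has these two properties, so (b) proves the Etingof–Kazhdan expectation. Part (a) also shows that classical and quantum simple highest weight modules have the same characters, and it gives the Drinfeld–Kohno theorem for every $\kappa\notin\Sigma$.

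Now let $\dim\mathfrak g<\infty$. Let $\hat{\mathfrak g}$ be the affinization for the form $\kappa(\,,)-\frac12\mathrm{Killing}$. For simple $\mathfrak g$ this is level $\kappa-h^\vee$. Let $\mathrm{KL}_\kappa$ be its Kazhdan–Lusztig category with weights in $\Lambda$; see §8.

**Theorem B.** The fusion product makes $\mathrm{KL}_\kappa$ a braided tensor category. It is braided equivalent to the category of finite-dimensional $\Lambda$-graded $U_q(\mathfrak g)$-modules.

Taking $\Lambda$ to be the integral weights, this covers:

- $\mathfrak{gl}(m|n)$, $\mathfrak{sl}(m|n)$ with $m\ne n$, $\mathfrak{osp}(m|2n)$, $F(4)$ and $G(3)$, for all $\kappa\notin\mathbb Q$;
- $D(2,1;a)$, for all $\kappa\notin\mathbb Q+\mathbb Qa$.

In particular, it proves the expectations of [BFGT, BFT] at all irrational levels.

We do not treat rational levels, the quotient $\mathfrak{psl}(n|n)$, or groups of weights for which $\kappa\in\Sigma$. When the form is rational and $\Lambda$ consists of all rational weights, the hypothesis of Theorem A is sharp. Indeed, for $\kappa\in\mathbb Q^\times$ choose $\lambda$ with $(\lambda,\alpha_1)=\kappa$. Then $\lambda-\alpha_1$ is a weight of the classical simple module of highest weight $\lambda$, but not of the quantum one.

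### Method

Our proof resembles in outline the method by which Finkelberg, Travkin and Yang [FTY] prove the Gaiotto equivalence for $F(4)$, following [Ga, TY]. A Jacquet-type functor extracts an algebra from the unknown braided category. Nontrivial monodromy forces this algebra to be the minimal one. Projective objects then turn the functor into an equivalence.

The new idea of [FTY] is to obtain the missing input by deformation from the classical point. It reaches transcendental parameters only. Our argument also involves the classical point: the kernel that controls the proof equals the kernel of its first-order term at $\hbar=0$, for every $\hbar$ satisfying (1). This is Proposition 3.

To extract the algebra we use Ševera's construction [Se], which he applies with a formal parameter. Lemma 4 makes it available for numerical $\hbar$. The description of quantum groups by modules and comodules over a braided Hopf algebra goes back to Majid [Ma], and is applied to vertex algebras in [CLR].

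## 2. The two categories

All morphisms are even. Let $\mathcal C$ be the category of $\Lambda$-graded superspaces with finite-dimensional weight spaces and with weights in a finite union of sets $\lambda-Q_+$. Give it the trivial associator and the braiding
$$c(v\otimes w)=\chi(v,w)\,w\otimes v,\qquad \chi(v,w)=(-1)^{|v||w|}q^{(\operatorname{wt}v,\operatorname{wt}w)}.$$
Fix an additive height function $\Lambda\to\mathbb Q$ equal to $1$ on each $\alpha_i$. The heights occurring in an object of $\mathcal C$ form a discrete set bounded above.

### The quantum category

Consider the free algebra on primitive generators $x_i$ of weight $-\alpha_i$ and parity $p_i$. It is a Hopf algebra in $\mathcal C$. Let $\langle x_{j_1}\cdots x_{j_n},y\rangle$ be the coefficient of $x_{j_1}\otimes\dots\otimes x_{j_n}$ in the iterated coproduct of $y$. Since $\chi$ is symmetric, this form is symmetric and invariant under word reversal $y\mapsto\bar y$.

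The quotient by its radical is the *Nichols algebra* $\mathfrak B$. It is the unique graded Hopf quotient in which the $x_i$ form a basis of the primitive elements [AS, §2]. It is the negative half of $U_q(\mathfrak g)$ in the definition of Lusztig and Yamane [Lu, Ya].

An object of $\mathcal O_q$ is an object $V$ of $\mathcal C$ with operators $E_i,F_i$ of weights $\alpha_i,-\alpha_i$ and parity $p_i$. Each of the two families satisfies the relations of $\mathfrak B$, and
$$E_jF_i-(-1)^{p_ip_j}F_iE_j=\delta_{ij}(K_i-K_i^{-1}),\tag{2}$$
where $K_i=q^{(\alpha_i,\mu)}$ on $V_\mu$. The usual denominator has been absorbed into $E_i$. The coproduct is
$$E_i\mapsto E_i\otimes K_i+1\otimes E_i,\qquad F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i.\tag{3}$$

Put $E_i'=K_i^{-1}E_i$. On a weight space, corresponding monomials in $E$ and $E'$ differ by a scalar independent of the order of the letters. So the two families satisfy the same weight-homogeneous relations.

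Let $a_V:\mathfrak B\otimes V\to V$ be the action in which $x_i$ acts by $F_i$. For dual homogeneous bases $\{y\},\{y^*\}$ of $\mathfrak B$, put
$$\delta_V(v)=\sum_y y\otimes\overline{y^*}(E')\,v.\tag{4}$$
The usual $R$-matrix braiding is
$$\check R_{V,W}=(a_W\otimes1)(1\otimes c_{V,W})(\delta_V\otimes1).\tag{5}$$

### The Drinfeld category

Let $\mathcal O$ be the category of weight $\mathfrak g$-modules whose underlying graded space is in $\mathcal C$. Take dual bases $h_k,h^k$ of $\mathfrak h$, and homogeneous bases $e_a$ of $\mathfrak n_+$ and $f_a$ of $\mathfrak n_-$ with $(e_a,f_b)=\delta_{ab}$. The invariant tensor
$$t=\sum_k h_k\otimes h^k+\sum_a\bigl(f_a\otimes e_a+(-1)^{|e_a|}e_a\otimes f_a\bigr)\tag{6}$$
acts on $X\otimes Y$ for $X,Y\in\mathcal O$.

Choose $\rho$ with $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. The Casimir operator $C$ commutes with $\mathfrak g$ and acts on a highest weight vector of weight $\lambda$ by $C(\lambda)=(\lambda,\lambda+2\rho)$. Moreover $2t=C_{X\otimes Y}-C_X\otimes1-1\otimes C_Y$. See [Ka, Chapter 2]; the same computations apply with Koszul signs.

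**Lemma 1.** Suppose $X$ and $Y$ have weights in $\lambda+Q$ and $\mu+Q$. Then the eigenvalues of $C$ on $X$ lie in $C(\lambda)+\Sigma$, and those of $t$ on $X\otimes Y$ lie in $(\lambda,\mu)+\Sigma$.

*Proof.* An eigenspace of $C$ is a submodule, so it contains a highest weight vector. Also $C(\lambda+\beta)-C(\lambda)\in\Sigma$ for $\beta\in Q$. This proves the first claim. The second follows because the three Casimir operators in the formula for $2t$ commute. ∎

Call an operator on a finite-dimensional space *nonresonant* if no two of its eigenvalues differ by a nonzero integer. For nonresonant $A,B$, the equation
$$\psi'=\Bigl(\frac Az+\frac B{z-1}\Bigr)\psi\tag{7}$$
has unique fundamental solutions on $(0,1)$ of the forms
$$W_0=(1+O(z))\,z^A,\qquad W_1=(1+O(1-z))\,(1-z)^B,$$
with first factors holomorphic near $0$ and $1$, respectively. Define $\Phi(A,B)$ by $W_0=W_1\Phi(A,B)$.

The function $s\mapsto\Phi(sA,sB)$ is holomorphic off the discrete set of resonant $s$. Near $s=0$ it is Drinfeld's universal series [Dr, NT]. So identities between these series continue analytically to $s=1$. In particular, $\Phi$ is compatible with linear maps intertwining two nonresonant pairs, and $\Phi(A,B)=1$ if $A$ and $B$ commute.

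Fix a sign $\varsigma=\pm1$. Let $\mathcal D$ be $\mathcal O$ with the usual tensor product, the associator
$$\Phi(\varsigma\hbar t_{12},\varsigma\hbar t_{23}):(X\otimes Y)\otimes Z\to X\otimes(Y\otimes Z),$$
and the braiding $b=\sigma e^{\pi i\hbar t}$, where $\sigma$ is the super flip. After decomposing each module by cosets of $Q$, the associator is defined by Lemma 1 and (1). Drinfeld's pentagon and hexagon identities hold by analytic continuation.

The convention of [EK] is $\varsigma=1$. For $\varsigma=-1$ we get their category for $-\hbar$ with the inverse braiding. This is the category that arises in §8. We prove Theorem A for both signs.

## 3. A kernel that does not change under deformation

**Lemma 2.** Let $A,B$ be nonresonant. Suppose that neither $B$ nor $A+B$ has a nonzero integer eigenvalue, and let $Av=0$. Then
$$e^{2\pi iB}\,\Phi(A,B)v=\Phi(A,B)v\quad\Longleftrightarrow\quad Bv=0.$$

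*Proof.* Put $w=\Phi(A,B)v$. If $Bv=0$, then $w=v$ and the left side holds.

Conversely, suppose $e^{2\pi iB}w=w$. The entire function $(e^{2\pi ix}-1)/x$ does not vanish on the spectrum of $B$, so $Bw=0$. Hence the solution $\psi=W_0v=W_1w$ is holomorphic at both $0$ and $1$. It therefore has trivial monodromy and is entire. Since (7) has a regular singularity at infinity, $\psi$ is a polynomial.

If $\psi$ has degree $d$, its leading coefficient is an eigenvector of $A+B$ with eigenvalue $d$. So $\psi$ is constant. Thus $v=w$ and $Bv=0$. ∎

From now on we write $XY$ for $X\otimes Y$. In composites of morphisms of $\mathcal D$, associators are understood.

Let $M_\lambda$ be the Verma module with even generator $v_\lambda$, and put $M=M_0$. Parity shifts of the $M_\lambda$ are also called Verma modules. Define
$$\Delta_{\lambda,\mu}:M_{\lambda+\mu}\to M_\lambda M_\mu,\qquad v_{\lambda+\mu}\mapsto v_\lambda\otimes v_\mu.$$
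These maps are coassociative in $\mathcal D$, because $\Phi$ fixes $v_\lambda\otimes v_\mu\otimes v_\nu$. With $\Delta=\Delta_{0,0}$ and the projection $\varepsilon:M\to\mathbb C$, the object $M$ is a coalgebra in $\mathcal D$. It is cocommutative: $b\Delta=\Delta$, since $t\Delta=0$.

Define functors from $\mathcal D$ to $\mathcal C$ by
$$G(X)=X/\mathfrak n_-X,\qquad\mathcal F(X)=G(MX).$$
The module $MX$ is free over $U(\mathfrak n_-)$ on $v_0\otimes X$. So $x\mapsto[v_0\otimes x]$ identifies $X$ with $\mathcal FX$ as a graded superspace. In particular $\mathcal F$ is exact.

Consider the morphism
$$k_X=\bigl(1_M\otimes(b_{X,M}b_{M,X}-1)\bigr)(\Delta\otimes1_X):MX\to MMX.$$

**Proposition 3.** We have $\ker G(k_X)=X^{\mathfrak n_+}$ and $\operatorname{ch}\ker k_X=\operatorname{ch}M\cdot\operatorname{ch}X^{\mathfrak n_+}$.

*Proof.* As a linear map, $k_X=(e^{2\pi i\hbar t_{23}}-1)\,\Phi\,(\Delta\otimes1)$. Put $k_X^0=t_{23}(\Delta\otimes1)$, with no associator inserted.

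On $M\otimes M\otimes X$, each of $t_{12}$, $t_{23}$ and $t_{12}+t_{23}$ is the operator $t$ between the middle copy of $M$ and another module. By Lemma 1 their eigenvalues lie in $\Sigma$. Also $t_{12}(\Delta\otimes1)=0$. By (1), Lemma 2 applies to each weight space of $MMX$ and of its quotient $G(MMX)$. It gives
$$\ker k_X=\ker k_X^0,\qquad\ker G(k_X)=\ker G(k_X^0).$$

The source and target of $k_X^0$ are free over $U(\mathfrak n_-)$ on $v_0\otimes X$ and $v_0\otimes M\otimes X$. By (6),
$$k_X^0(v_0\otimes x)=v_0\otimes\sum_a f_av_0\otimes e_ax.$$
The vectors $f_av_0$ are linearly independent. So $k_X^0$ is obtained by applying $U(\mathfrak n_-)\otimes-$ to a linear map with kernel $X^{\mathfrak n_+}$. Both claims follow. ∎

## 4. The tensor structure on $\mathcal F$

Let $\gamma:G(XY)\to GX\otimes GY$ be the natural projection. We use the same letter for its iterates.

Every term of the second sum in (6) has a factor in $\mathfrak n_-$. Hence $\gamma$ intertwines $t$ with $\sum h_k\otimes h^k$. These Cartan operators commute with one another. So $\gamma$ takes $\Phi$ to $1$ and $b$ to $c$. In other words, $G$ is a braided colax monoidal functor.

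For a right $M$-comodule $(P,d:P\to PM)$ in $\mathcal D$, put
$$\theta_{P,Y}=\gamma\,G(d\otimes1_Y):G(PY)\to GP\otimes G(MY).$$

**Lemma 4.** If $P$ is graded free over $U(\mathfrak n_-)$, then $\theta_{P,Y}$ is an isomorphism.

*Proof.* We first treat Verma modules. Put
$$\phi_{\lambda,\nu}=\gamma\,G(\Delta_{\lambda,\nu}\otimes1):G(M_{\lambda+\nu}Y)\to G(M_\lambda)\otimes G(M_\nu Y).$$
Trivialize the line $G(M_\lambda)$ by $v_\lambda$. Coassociativity and the counit give
$$\phi_{\mu,\nu}\,\phi_{\lambda,\mu+\nu}=\phi_{\lambda+\mu,\nu},\qquad\phi_{0,\nu}=1.$$
So $\phi_{-\lambda,\lambda+\nu}$ is a two-sided inverse of $\phi_{\lambda,\nu}$. This proves the lemma for $(M_\lambda,\Delta_{\lambda,0})$, and hence for its parity shift.

In general, let $P^s$ be the $U(\mathfrak n_-)$-span of the vectors of height at least $s$. It is a $\mathfrak g$-submodule. It is also a subcomodule, since $M$ has no positive heights.

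Each successive quotient of this filtration is free on generators of a single height. It is therefore a finite sum of Verma modules. By the weights and the counit axiom, the coaction sends each such generator $v$ to $v\otimes v_0$. So $\theta$ is invertible on each successive quotient.

The source and target of $\theta$ are exact on short exact sequences of $U(\mathfrak n_-)$-free modules. Hence $\theta_{P^s,Y}$ is invertible for all $s$. In any fixed weight it agrees with $\theta_{P,Y}$ for $s\ll0$. ∎

Apply this to $MX$ with the coaction $d_X=(1\otimes b_{M,X})(\Delta\otimes1)$, and to $MM$ with the coaction $1\otimes\Delta$. Put $H=\mathcal FM=G(MM)$. We obtain natural isomorphisms
$$J_{X,Y}=\gamma\,G(d_X\otimes1):\mathcal F(XY)\to\mathcal FX\otimes\mathcal FY,$$
$$\tau_X=\gamma\,G(1\otimes\Delta\otimes1):G(MMX)\to H\otimes\mathcal FX.$$

Since $M$ is a coalgebra, the maps $d_X\otimes1$ make $X\mapsto MX$ a colax monoidal functor. Composing with $G$ shows that $(\mathcal F,J)$ is a tensor functor to $\mathcal C$. In particular $H$ is a coalgebra, with coproduct $\Delta_H=J_{M,M}\mathcal F(\Delta)$.

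## 5. The Hopf algebra and the braiding

The constructions in this section follow [Se, §3], where the module and braiding statements are indicated in a remark. We include proofs.

Let $\eta=G(\Delta):\mathbb C\to H$, and write $1\in H$ for $\eta(1)$. Define
$$a_X=G(1\otimes\varepsilon\otimes1)\,\tau_X^{-1}:H\otimes\mathcal FX\to\mathcal FX,\qquad m=a_M.$$
Coassociativity, cocommutativity and $\phi_{0,0}=1$ give
$$\tau_X\,G(\Delta\otimes1)=J_{M,X}\,G(\Delta\otimes1)=\eta\otimes1.\tag{8}$$

**Proposition 5.** The object $H$ is a connected graded Hopf algebra in $\mathcal C$. Each $\mathcal FX$ is naturally an $H$-module, and $J$ is $H$-linear. If $X$ is a Verma module, then $\mathcal FX$ is generated over $H$ by its top vector.

*Proof. Associativity.* Give $MMM$ the coaction on its last factor. By coassociativity,
$$(1\otimes\tau_X)\tau_{MX}=(\tau_M\otimes1)\theta_{MMM,X}:G(MMMX)\xrightarrow{\ \sim\ }H\otimes H\otimes\mathcal FX.$$
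After precomposition with this isomorphism, both $a_X(1\otimes a_X)$ and $a_X(m\otimes1)$ become $G(1\otimes\varepsilon\otimes\varepsilon\otimes1)$. By (8), $1$ acts as the identity.

*Generation.* The map $\tau_{M_\lambda}G(1\otimes\Delta_{0,\lambda})$ is a section of $a_{M_\lambda}$. By coassociativity it equals
$$(1\otimes G(\Delta_{0,\lambda}))\,\gamma_{MM,M_\lambda}\,G(1\otimes\Delta_{0,\lambda}).$$
Its image thus lies in $H\otimes v_\lambda$, so $\mathcal FM_\lambda=Hv_\lambda$. For $\lambda=0$ the section is $h\mapsto h\otimes1$. Hence $1$ is also a right unit.

*Linearity of $J$.* For morphisms $s:A\to A'A''$ and $s':B\to B'B''$ in a braided category, put
$$s*s'=(1\otimes b_{A'',B'}\otimes1)(s\otimes s'):AB\to(A'B')(A''B'').$$
This operation is associative by the hexagon axioms, and it is compatible with $\gamma$. We have $J_{X,Y}=\gamma G(\Delta*1_{XY})$ and $\Delta_H=\gamma G(\Delta*\Delta)$. Cocommutativity gives $(\Delta*\Delta)\Delta=(\Delta\otimes\Delta)\Delta$. Therefore
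$$(\Delta_H*J_{X,Y})\,\tau_{XY}=\gamma\,G\bigl(\Delta*((\Delta*\Delta)\Delta)*1_{XY}\bigr)=(\tau_X\otimes\tau_Y)\,\gamma\,G(\Delta*\Delta*1_{XY}).$$
Applying $a_X\otimes a_Y$ to the right side gives $J_{X,Y}G(1\otimes\varepsilon\otimes1)=J_{X,Y}a_{XY}\tau_{XY}$. Thus
$$(a_X\otimes a_Y)(\Delta_H*J_{X,Y})=J_{X,Y}\,a_{XY},$$
which is the required linearity. Tensoring with an odd line now extends the generation statement to parity shifts.

Taking $X=Y=M$ and precomposing with $1\otimes\mathcal F(\Delta)$ shows that $\Delta_H$ is multiplicative. Finally, $H$ has weights in $-Q_+$ and $H_0=\mathbb C1$. So it is a connected graded bialgebra, and hence a Hopf algebra. ∎

Define
$$\delta_X=J_{M,X}\,G\bigl((1\otimes b_{X,M}b_{M,X})(\Delta\otimes1)\bigr):\mathcal FX\to H\otimes\mathcal FX.$$
By (8), $\delta_X-\eta\otimes1=J_{M,X}G(k_X)$. So Proposition 3 identifies the *coinvariant* vectors:
$$\{v\in\mathcal FX:\delta_Xv=1\otimes v\}=X^{\mathfrak n_+}.\tag{9}$$

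**Proposition 6.** The transported braiding $R_{X,Y}=J_{Y,X}\mathcal F(b_{X,Y})J_{X,Y}^{-1}$ is
$$R_{X,Y}=(a_Y\otimes1)(1\otimes c)(\delta_X\otimes1).\tag{10}$$
The maps $\delta_X$ are natural coactions, and $J$ is a map of comodules.

*Proof.* The hexagon axiom gives
$$(1_M\otimes b_{MX,Y})(\Delta\otimes1_{XY})=(d_Y\otimes1_X)(1_M\otimes b_{X,Y}).\tag{11}$$
Using this with $Y=M$, we get $\delta_X=\gamma G(r)$, where
$$r=(1_M\otimes b_{MX,M})(\Delta\otimes1_{XM})\,d_X.$$
Consequently $(1\otimes c)(\delta_X\otimes1)J_{X,Y}=\gamma G(u)$, where
$$u=(1_{MM}\otimes b_{MX,MY})(r\otimes1_{MY})(d_X\otimes1_Y).$$

Now use $(d_X\otimes1)d_X=(1\otimes\Delta)d_X$, the hexagon axiom and naturality of $b$. They give $u=(1_M\otimes\Delta\otimes1_{YMX})\,u'$, where
$$u'=(1_M\otimes b_{MX,MY})(\Delta\otimes1_{XMY})(d_X\otimes1_Y):MXY\to(MMY)(MX).$$
So $\gamma G(u)=(\tau_Y\otimes1)\gamma G(u')$. Applying $a_Y\otimes1$ yields $\gamma G\bigl((1_M\otimes\varepsilon\otimes1)u'\bigr)$. By the counit axiom, $(1_M\otimes\varepsilon\otimes1)u'$ is the left side of (11). The result is therefore $J_{Y,X}\mathcal F(b_{X,Y})$, which proves (10).

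In particular $\delta_X(v)=R_{X,M}(v\otimes1)$. Naturality for $\Delta$ and one hexagon give
$$(\Delta_H\otimes1)R_{X,M}=(1\otimes R_{X,M})(R_{X,M}\otimes1)(1\otimes\Delta_H).$$
Evaluating on $v\otimes1$ shows that $\delta_X$ is coassociative. Naturality for $\varepsilon$ gives the counit axiom. By the other hexagon and (10), $J$ transports $\delta_{XY}$ to
$$(R_{X,M}\otimes1)(1\otimes\delta_Y)=(m\otimes1\otimes1)(1\otimes c\otimes1)(\delta_X\otimes\delta_Y).$$
This is the tensor product coaction. ∎

## 6. Identification with the quantum group

Let $x_i\in H=\mathcal FM$ correspond to $f_iv_0\in M$. It spans $H_{-\alpha_i}$ and is primitive for weight reasons.

**Proposition 7.** We have $H=\mathfrak B$. In particular $\operatorname{ch}\mathfrak B=\operatorname{ch}U(\mathfrak n_-)$.

*Proof.* The vectors $f_iv_0$ are killed by $\mathfrak n_+$ and generate $\ker\varepsilon$. So $\ker\varepsilon$ is the sum of the images of the corresponding Verma modules. Exactness of $\mathcal F$ and Proposition 5 show that the augmentation ideal of $H$ is $\sum_iHx_i$. By induction on degree, the $x_i$ generate $H$.

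It remains to show that there are no other primitive elements. Let $M^\vee$ be the dual Verma module of weight $0$, that is, the graded module coinduced from the trivial $(\mathfrak h\oplus\mathfrak n_-)$-module. It has the character of $M$ and contains the trivial module $\mathbb C$.

As an $\mathfrak n_+$-module, $M^\vee$ is the graded dual of $U(\mathfrak n_+)$. So $(M^\vee)^{\mathfrak n_+}=\mathbb C$. Similarly $(M^\vee/\mathbb C)^{\mathfrak n_+}$ is dual to $\mathfrak n_+/[\mathfrak n_+,\mathfrak n_+]$, so its weights are the $-\alpha_i$.

Compose $\delta_{M^\vee}$ with projection of the second factor onto its top line. This gives a comodule map $\pi:\mathcal FM^\vee\to H$. Any nonzero graded subcomodule contains a coinvariant vector, namely a vector of maximal height. By (9), the coinvariants of $\mathcal FM^\vee$ form the top line, on which $\pi$ is injective. So $\pi$ is injective, and it is bijective by comparison of characters.

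Thus $H/\mathbb C1\cong\mathcal F(M^\vee/\mathbb C)$ as comodules. The primitive elements of $H$ embed into the coinvariants of $H/\mathbb C1$. By (9) again, these have only the weights $-\alpha_i$. Hence $H$ is the Nichols algebra. ∎

On $\mathcal FX$, let $F_i$ be the action of $x_i$. Define $E_i'$ by
$$\delta_X(v)=1\otimes v+\sum_ix_i\otimes E_i'v+(\text{terms of higher degree in }H),$$
and put $E_i=K_iE_i'$.

**Proposition 8.** These operators make $\mathcal F$ a braided tensor functor $\mathcal D\to\mathcal O_q$. It takes Verma modules to Verma modules. The common kernel $(\mathcal FX)^E$ of the $E_i$ equals $X^{\mathfrak n_+}$.

*Proof.* Coassociativity gives $\bar w(E')v=(\langle w,-\rangle\otimes1)\,\delta_Xv$ for every word $w$. Hence the $E_i'$ satisfy the relations of $\mathfrak B$, and $\delta_X$ is given by (4). With (9), this proves the last assertion.

The map $R_{X,M}$ is $H$-linear, so
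$$R_{X,M}\bigl(x_i\cdot(v\otimes1)\bigr)=x_i\cdot\delta_X(v).$$
Here $x_i\cdot(v\otimes1)=F_iv\otimes1+\chi(x_i,v)\,v\otimes x_i$. Use (10) and compare coefficients of $x_j$ in the first factor:
$$E_j'F_iv+\delta_{ij}K_i^{-2}v=\delta_{ij}v+(-1)^{p_ip_j}q^{(\alpha_i,\alpha_j)}F_iE_j'v.$$
Multiplying on the left by $K_j$ gives (2).

Since $J$ respects actions and coactions, $F_i$ and $E_i'$ act on a tensor product by $F_i\otimes1+K_i^{-1}\otimes F_i$ and $E_i'\otimes1+K_i^{-1}\otimes E_i'$. This is (3). The braiding (10) is (5).

Finally, $\mathcal FM_\lambda$ is generated by its top vector and has character $e^\lambda\operatorname{ch}\mathfrak B$. So it is the quantum Verma module. The same applies to parity shifts. ∎

## 7. Proof of Theorem A

**Lemma 9.** Let $\mathcal F':\mathcal O\to\mathcal O_q$ be a functor that is the identity on underlying graded superspaces and takes Verma modules to Verma modules. Suppose that $\operatorname{ch}(\mathcal F'X)^E=\operatorname{ch}X^{\mathfrak n_+}$ for all $X$. Then $\mathcal F'$ is an equivalence.

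*Proof.* The functor is exact and faithful. A homogeneous $x\in X^{\mathfrak n_+}$ is the image of the top vector under a map from a Verma module. So $x\in(\mathcal F'X)^E$, and $x$ generates the same subspace under $\mathfrak g$ as under $U_q(\mathfrak g)$. The hypothesis on characters gives $(\mathcal F'X)^E=X^{\mathfrak n_+}$.

*Every subobject $N\subset\mathcal F'X$ is a $\mathfrak g$-submodule.* Let $X'$ be the largest $\mathfrak g$-submodule contained in $N$. If $N\ne X'$, take a homogeneous vector of maximal height in $N/X'$. It lies in $\mathcal F'(X/X')^E$. By the previous paragraph, it generates a nonzero $\mathfrak g$-submodule inside $N/X'$. This contradicts the choice of $X'$.

*Fullness.* The graph of a morphism $\mathcal F'X\to\mathcal F'Y$ is a subobject of $\mathcal F'(X\oplus Y)$. So it is a $\mathfrak g$-submodule, and the morphism is $\mathfrak g$-linear.

*Essential surjectivity.* First let $N\in\mathcal O_q$ be generated by a homogeneous vector $w$ of weight $\lambda$. Choose $n$ such that all monomials in the $E_i$ of degree greater than $n$ kill $w$.

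Let $P$ be the universal $\mathfrak g$-module generated by a vector $p$ that has the weight and parity of $w$ and is killed by the part of $U(\mathfrak n_+)$ of height greater than $n$. Then $P\in\mathcal O$, and
$$\operatorname{ch}P=e^\lambda\,\operatorname{ch}U(\mathfrak n_-)\,\operatorname{ch}U(\mathfrak n_+)_{\le n}.$$
By the claim about subobjects, $p$ generates $\mathcal F'P$.

Let $S\subset\mathcal F'P\oplus N$ be generated by $(p,w)$. By (2), it is spanned by the vectors $y(F)y'(E)(p,w)$ with $y,y'\in\mathfrak B$ and $\deg y'\le n$. Proposition 7 gives $\operatorname{ch}S\le\operatorname{ch}P$ coefficientwise. So the surjection $S\to\mathcal F'P$ is an isomorphism. Thus $N$ is a quotient of $\mathcal F'P$, and by the claim about subobjects it lies in the essential image.

A finitely generated object is a quotient of a finite sum of cyclic ones, so it also lies in the essential image. An arbitrary $N$ is an increasing union of finitely generated subobjects. By full faithfulness, the inclusions lift to inclusions of $\mathfrak g$-modules. Their union $X$ has the character of $N$, so $X\in\mathcal O$, and $\mathcal F'X\cong N$. ∎

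Proposition 8 and Lemma 9 prove Theorem A(a).

For (b), let $\mathcal F'$ be as in the statement, and put $T=\mathcal F^{-1}\mathcal F'$. This is an exact linear braided tensor endofunctor of $\mathcal D$. It preserves characters, and $TM\cong M$.

The space $\operatorname{Hom}(M,MM)$ is one-dimensional, so $T(\Delta)$ corresponds to a nonzero multiple of $\Delta$. The morphism $k_X$ is built from $\Delta$ and the braided tensor structure alone. Hence $T(\ker k_X)\cong\ker k_{TX}$. Propositions 3 and 8 now give
$$\operatorname{ch}X^{\mathfrak n_+}=\operatorname{ch}(TX)^{\mathfrak n_+}=\operatorname{ch}(\mathcal FTX)^E=\operatorname{ch}(\mathcal F'X)^E.$$
So Lemma 9 applies to $\mathcal F'$.

If $\mathfrak g$ is a Lie algebra, every construction above preserves purely even modules. This completes the proof of Theorem A. ∎

## 8. Proof of Theorem B

Let $\dim\mathfrak g<\infty$. It remains to identify $\mathrm{KL}_\kappa$ with the subcategory $\mathcal D^{\mathrm{fd}}$ of finite-dimensional objects of $\mathcal D$. This is the classical KZ argument. We give it to check that it needs no semisimplicity and to determine the sign $\varsigma$.

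Write $\xi$ for the loop variable. The objects of $\mathrm{KL}_\kappa$ are the finitely generated smooth $\hat{\mathfrak g}$-modules, with the central element acting by $1$, on which:

- $\mathfrak g[\xi]$ acts locally finitely;
- $\xi\mathfrak g[\xi]$ acts locally nilpotently;
- $\mathfrak h$ acts semisimply with weights in $\Lambda$.

For $V\in\mathcal D^{\mathrm{fd}}$, let $\hat V$ be the Weyl module induced from the $\mathfrak g[\xi]$-module $V$, on which $\xi\mathfrak g[\xi]$ acts by zero.

Write $t=\sum y^a\otimes y_a$, and choose $\rho$ so that $C=\sum y^ay_a$. On a vector $v$ killed by $\xi\mathfrak g[\xi]$, the Sugawara operators satisfy
$$L_0v=\tfrac\hbar2Cv,\qquad L_{-1}v=\hbar\sum_a(y^a\xi^{-1})\,y_av.\tag{12}$$

**Lemma 10.** The functor $V\mapsto\hat V$ is an equivalence of abelian categories $\mathcal D^{\mathrm{fd}}\to\mathrm{KL}_\kappa$. The contragredient of $\hat V$ is $\widehat{V^*}$.

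*Proof.* We may assume that $N\in\mathrm{KL}_\kappa$ has weights in one coset $\lambda+Q$. Put $\Gamma=\hbar(\frac12C(\lambda)+\Sigma)$. The module $N$ has a finite filtration by quotients of Weyl modules. By (12) and Lemma 1, $L_0$ is locally finite with eigenvalues in $\Gamma+\mathbb N$.

By (1), the sets $\Gamma+n$ for $n\in\mathbb Z$ are disjoint. They define a grading $N=\bigoplus_{n\ge0}N(n)$ with finite-dimensional pieces. It is preserved by morphisms and inherited by subquotients.

The lowest nonzero piece of any nonzero subquotient is killed by $\xi\mathfrak g[\xi]$. By (12) and Lemma 1, it has degree $0$. The map $\widehat{N(0)}\to N$ is bijective in degree $0$, so its kernel and cokernel vanish. Thus $N\mapsto N(0)$ is an inverse functor.

The operator $C$ has the same spectrum on $V$ and $V^*$. So the contragredient of $\hat V$ has a grading of the same kind, with $V^*$ in degree $0$. The same argument applies to it. ∎

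We use the standard definitions of [HLZ], with Koszul signs. The fusion product $N_1\boxtimes N_2$ is the target of a universal even logarithmic intertwining operator $\mathcal Y$. The associator $\mathcal A$ and the braiding $\mathcal R$ are characterized by
$$\mathcal A\,\mathcal Y\bigl(\mathcal Y(u,z_1-z_2)v,z_2\bigr)w=\mathcal Y(u,z_1)\mathcal Y(v,z_2)w\qquad(z_1>z_2>z_1-z_2>0),\tag{13}$$
$$\mathcal R\,\mathcal Y(u,z)v=(-1)^{|u||v|}e^{zL_{-1}}\mathcal Y(v,e^{\pi i}z)u.\tag{14}$$
We show that all three exist, and compute them.

**The fusion product.** We use the standard description of intertwining operators by conformal blocks; see [HLZ, Part III, Proposition 4.8] and [FB, Theorem 9.3.3], whose proofs apply with Koszul signs. It says that evaluation at $z=1$ identifies intertwining operators from $N_1\otimes N_2$ to $N_3$ with functionals on $N_3'\otimes N_1\otimes N_2$ invariant under $\mathfrak g\otimes\mathbb C[\xi^{\pm1},(\xi-1)^{-1}]$. Here $N_3'$ is the contragredient, and the three modules are placed at $\infty,1,0$.

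Take $N_1=\hat U$, $N_2=\hat V$ and $N_3=\hat W$. By Lemma 10, $N_3'$ is also a Weyl module. A rational function can have arbitrary principal parts at the three points, and these determine it up to a constant. So Frobenius reciprocity identifies the invariant functionals with $\operatorname{Hom}_{\mathfrak g}(U\otimes V,W)$.

Consequently $\hat U\boxtimes\hat V=\widehat{U\otimes V}$. Let $\pi_0$ denote projection to degree $0$. Conjugation by $z^{L_0}$, together with (12), shows that the universal operator satisfies
$$\pi_0\,\mathcal Y(u,z)v=z^{\hbar t}(u\otimes v)\qquad(u\in U,\ v\in V).\tag{15}$$
The unit constraints are the usual ones in degree $0$. Formulas (14) and (15) give $\mathcal R=\sigma e^{\pi i\hbar t}$ in degree $0$.

**The associator.** Put $z_0=z_1-z_2$. Consider the product $\mathcal Y(u,z_1)\mathcal Y(v,z_2)w$ and the iterate $\mathcal Y(\mathcal Y(u,z_0)v,z_2)w$ as formal series. Restrict them to $U\otimes V\otimes W$ and apply $\pi_0$. This gives series $P$ and $I$ with coefficients in $\operatorname{End}(U\otimes V\otimes W)$.

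On a Weyl module, $L_0$ is the degree operator plus the endomorphism induced by $\hbar C/2$. Conjugation by powers of $L_0$ and naturality of $\mathcal Y$ therefore give
$$P=z_1^{\hbar(t_{12}+t_{13})}z_2^{\hbar t_{23}}\bigl(1+O(z_2/z_1)\bigr),\qquad I=z_2^{\hbar(t_{13}+t_{23})}z_0^{\hbar t_{12}}\bigl(1+O(z_0/z_2)\bigr).\tag{16}$$
The last factors are formal power series in the indicated ratios.

By the Jacobi identity, the matrix coefficients of the product and of the iterate satisfy the same Ward identities. That is, both are invariant under $\mathfrak g$-valued rational functions with poles at $z_1,z_2,0,\infty$. Use the functions $(\xi-z_1)^{-n}$, $(\xi-z_2)^{-n}$, $\xi^{-n}$ and $\xi^n$, and induct on total degree. This expresses every matrix coefficient through the entries of $P$, respectively $I$. The coefficients lie in $\mathbb C[z_1^{\pm1},z_2^{\pm1},z_0^{-1}]$ and are the same in both cases. So it suffices to prove convergence and (13) in degree $0$.

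Set $z_1=1$, $z_0=z$ and $z_2=1-z$. Differentiation in $z_2$ replaces $v$ by $L_{-1}v$. By (12) and the Ward identity for $(\xi-z_2)^{-1}$, both $P$ and $I$ satisfy
$$\Psi'=\Psi\cdot\hbar\Bigl(\frac{t_{12}}z+\frac{t_{23}}{z-1}\Bigr).$$
This equation has regular singularities. So the series in (16) converge for $|z_2|<|z_1|$ and $|z_0|<|z_2|$, respectively.

The inverses of $P$ and $I$ satisfy (7) with $A=-\hbar t_{12}$ and $B=-\hbar t_{23}$. By (16), $I^{-1}=W_0$ and $P^{-1}=W_1$. Hence
$$P=\Phi(-\hbar t_{12},-\hbar t_{23})\,I.$$
Rescaling $(z_1,z_2)$ by $s>0$ multiplies both sides by $s^{\hbar(t_{12}+t_{13}+t_{23})}$, which commutes with $\Phi$. So the identity holds throughout the region in (13).

Thus $\mathcal A$ exists and is induced by $\Phi(-\hbar t_{12},-\hbar t_{23})$. The functor $V\mapsto\hat V$ therefore carries the tensor product, unit, associator and braiding of $\mathcal D^{\mathrm{fd}}$, with $\varsigma=-1$, to those defined by fusion. In particular the latter satisfy the axioms of a braided tensor category.

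The equivalence of Theorem A preserves dimensions. It restricts to a braided equivalence between $\mathcal D^{\mathrm{fd}}$ and the finite-dimensional objects of $\mathcal O_q$. This proves Theorem B. ∎
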